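\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}
\usepackage[margin=1in]{geometry}

\newcommand{\sF}{\mathscr{F}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\sK}{\mathscr{K}}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\Nlc}{Nlc}
\DeclareMathOperator{\Wr}{Wr}
\DeclareMathOperator{\Spec}{Spec}
\renewcommand{\phi}{\varphi}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\newtheorem{thm}{Theorem}[section]
\newtheorem{question}[thm]{Question}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
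\newtheorem{say}[thm]{}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Openness of log canonicity for foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{32S65, 14E30, 14B05}

\begin{abstract}
We show that the log canonical locus of a foliation of arbitrary rank on a normal complex variety is Zariski open.
\end{abstract}

\maketitle

{\small\tableofcontents}

\section{Introduction}

This paper answers the following question from \cite[Section 3]{CS}.

\begin{question}[P. Cascini and C. Spicer]\label{question}
Let $\sF$ be a foliation on a normal complex variety, with $K_\sF$ $\Q$-Cartier. Do the points at which $\sF$ is log canonical form a Zariski open set?
\end{question}

In rank one the answer is yes, because a singular vector field is log canonical exactly when its linear part is not nilpotent (\cite[Fact I.ii.4]{MP}). It is also yes on threefolds and for algebraically integrable foliations, where reduction of singularities is available (see \cite[Section 3]{CS}). Log canonical foliations with locally free tangent sheaf are studied in \cite{LF}. We treat the general case.

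A \emph{foliated pair} $(\sF,\Delta)$ on a normal variety $X$ consists of a foliation $\sF\subseteq T_X$ and an effective $\Q$-divisor $\Delta$ such that $K_\sF+\Delta$ is $\Q$-Cartier. Given a prime divisor $P$ over $X$, let $a(P,\sF,\Delta)$ be its discrepancy, and put $\epsilon(P)=0$ if $P$ is invariant and $\epsilon(P)=1$ otherwise. The \emph{non-log canonical locus} $\Nlc(\sF,\Delta)$ is the union of the centers of all $P$ with $a(P,\sF,\Delta)<-\epsilon(P)$.

\begin{thm}\label{thm:main}
Let $(\sF,\Delta)$ be a foliated pair on a normal complex variety $X$. Then $\Nlc(\sF,\Delta)$ is Zariski closed.
\end{thm}

\begin{rem}
Nothing is assumed about the singularities of $X$ beyond normality. In particular, $K_X$ need not be $\Q$-Cartier.
\end{rem}

\begin{rem}
Suppose that $(\sF,\Delta)$ is log canonical, and let $\Theta$ be an effective $\Q$-Cartier $\Q$-divisor. Then the foliated log canonical threshold $x\mapsto\lct_x(\sF,\Delta;\Theta)$ is Zariski lower semicontinuous. Indeed, the set where it is at most $c$ is the intersection of the sets $\Nlc(\sF,\Delta+t\Theta)$ over all rational $t>c$.
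\end{rem}

The proof does not use reduction of singularities of foliations. We first reduce to the case where $X$ is $\Q$-factorial and klt, using the positivity theorem of Campana and P\u{a}un. The next step is to replace an arbitrary divisor violating log canonicity by a much more special one. A prime divisor $S$ over a klt point $x\in X$ is a \emph{Koll\'ar component} if there is a projective birational morphism $Y\to X$, an isomorphism over $X\setminus\{x\}$, whose fiber over $x$ has support $S$, with $(Y,S)$ plt and $-S$ relatively ample.

\begin{prop}\label{prop:kollar}
Let $(\sF,\Delta)$ be a foliated pair of positive rank on a $\Q$-factorial klt variety $X$ of dimension at least $2$, and let $x\in\Nlc(\sF,\Delta)$ be a closed point. Then $a(S,\sF,\Delta)<-\epsilon(S)$ for some Koll\'ar component $S$ over $x$.
\end{prop}

To prove this, we degenerate $X$ to a cone and control the limit with Wronskians along the leaves. Birkar's boundedness theorems then show that log canonicity, when it fails at a point, fails by a definite fraction of the log discrepancy of $X$ (Corollary \ref{cor:gap}). Valuations with this property, suitably normalized, form a compact set, and Theorem \ref{thm:main} follows.

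Several of the ideas come from other settings. Passing from valuations to Koll\'ar components is modeled on \cite{LX}. Wronskians along a foliation are the extactic polynomials of \cite{Per}, and the localization of norms in Lemma \ref{lemma:degeneration} is that of \cite[Chapter 1]{Ber}. The induction between local and global statements in Section \ref{sec:gap} follows the pattern of \cite{McP,HMX}. For foliated surfaces, a gap like that of Corollary \ref{cor:gap} appears in \cite{SS}.

\section{Preliminaries: valuations and polyvector fields}

Varieties are complex and quasi-projective, and divisors have rational coefficients. We use the minimal model program as in \cite{KM,BCHM}. A boundary is \emph{standard} if its coefficients lie in $\{1-1/m\mid m\ge1\}\cup\{1\}$.

\subsection{Valuations}

\begin{say}\label{say:valuations}
A \emph{valuation on} a normal variety $Y$ is a real valuation of $\C(Y)$, trivial on $\C$, with a center on $Y$. We use the topology of pointwise convergence, and identify a prime divisor $P$ over $Y$ with $\ord_P$. A \emph{model} $(V,E)$ of $Y$ is a projective resolution $V\to Y$ with a reduced simple normal crossing divisor $E$ containing the exceptional locus and the strict transforms of the divisors under consideration.

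The log discrepancy of a pair $(Y,B)$ is denoted by $A_{Y,B}$, or by $A_B$, and by $A_Y$ when $B=0$. By \cite{JM,BdFFU}, it extends to a lower semicontinuous function on valuations, and
\begin{equation}\label{eq:A}
A_B(u)=\sum_{P\subseteq E}u(P)A_B(P)+A_{V,E}(u).
\end{equation}
Here $A_{V,E}\ge0$, and the sum is a continuous function of $u$ that increases to $A_B(u)$ as the model gets higher. If $(Y,B)$ is klt, then $u(\Theta)\le A_B(u)/\lct(Y,B;\Theta)$ for every effective Cartier divisor $\Theta$. It follows that the sets $\{A_B\le a\}$ are compact.
\end{say}

\subsection{Twisted fields}

Restricting a logarithmic polyvector field to a divisor gives a polyvector field on the normal bundle. As we do this repeatedly, we allow torus factors from the outset.

\begin{defn}
A \emph{twisted field} on a normal variety $Y$ is a pair $(\xi,D)$, where $D$ is a $\Q$-Cartier divisor on $Y$, and $\xi$ is a nonzero rational $r$-vector field on $Y\times\mathbb{G}_m^k$ invariant under the torus, for some $r,k\ge0$. Let $t_1,\dots,t_k$ be the coordinates of the torus and $e_i=t_i\partial_{t_i}$. We write $\xi=\sum_I\xi_I\wedge e_I$, with $\xi_I$ rational polyvector fields on $Y$. For a valuation $u$ on $Y$, put
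$$u(\xi)=\inf u\big(\xi(d\log f_1,\dots,d\log f_r)\big)\quad\text{and}\quad\phi(u)=u(\xi)+u(D),$$
where each $f_j$ ranges over the products of an element of $\C(Y)^*$ and a Laurent monomial in the $t_i$. We call $\phi$ the \emph{weight function} of $(\xi,D)$. It is homogeneous and upper semicontinuous. We do not distinguish between $(\xi,D)$ and $(f\xi,D-\dv f)$ for $f\in\C(Y)^*$.
\end{defn}

\begin{say}\label{say:ideal}
Let $(V,E)$ be a model, and let $\fb$ be the fractional ideal generated by the values of $\xi$ on the vector bundle $\Omega^1_V(\log E)\oplus\bigoplus_i\sO_V\,d\log t_i$.
\begin{enumerate}
\item We have $u(\xi)\le u(\fb)$ for every $u$, since this bundle is locally generated by forms $d\log f$.
\item Equality holds if $u$ is monomial with respect to $(V,E)$, since then $u(\partial f)\ge u(f)$ for every logarithmic vector field $\partial$. So $\phi$ is continuous and rational piecewise linear on each cone of monomial valuations.
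\item We have $\ord_P\xi\ge\ord_P\fb-A_{V,E}(P)$ for every prime divisor $P$ over $V$. Indeed, contraction with a local generator of $\sO_V(K_V+E)$ turns logarithmic polyvector fields into logarithmic forms. It adds $A_{V,E}(P)$ to the order along $P$, measured in logarithmic frames, and logarithmic forms pull back to logarithmic forms.
\end{enumerate}
\end{say}

\begin{lemma}\label{lemma:approx}
Every model $(V,E)$ is dominated by a model $(V',E')$ such that, for all valuations $u$ on $Y$,
$$\sum_{P\subseteq E'}u(P)\phi(P)\ge\phi(u)-A_{V,E}(u).$$
\end{lemma}

\begin{proof}
Choose $(V',E')$ so that $\fb\sO_{V'}$ is invertible with divisor supported on $E'$. By \ref{say:ideal}(3) and \eqref{eq:A}, the left hand side is at least $u(\fb)+u(D)-A_{V,E}(u)$. Now apply \ref{say:ideal}(1).
\end{proof}

\begin{defn}
Given $h_1,\dots,h_k\in\C(Y)^*\otimes\Q$, the associated \emph{gauge transformation} fixes the $e_i$ and sends a rational vector field $\partial$ on $Y$ to $\partial+\sum_i(\partial\log h_i)e_i$. It does not change $u(\xi)$.

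Let $B$ be a boundary, and let $P\subset Y$ be a prime divisor, with coefficients $b$ in $B$ and $d$ in $D$. Choose \'etale coordinates $z,y_2,\dots,y_n$ at a general point of $P=\{z=0\}$. We say that $(\xi,D)$ is \emph{$B$-regular along $P$} if, after a gauge transformation, every $\xi_I$ can be written as
$$\xi_I=\partial_z\wedge\alpha+\beta,$$
where $\alpha$ and $\beta$ involve only the $\partial_{y_j}$, the coefficients of $\alpha$ have order at least $b-d$ along $P$, and those of $\beta$ have order at least $-d$. Since $0\le b\le1$, this does not depend on the coordinates. We say that $(\xi,D)$ is \emph{$B$-regular} if it is so along every $P\subset Y$.
\end{defn}

\begin{rem}\label{rem:regular}
If $\phi(P)\ge0$, then regularity along $P$ holds for any $b$ and in any gauge. When $b=1$, regularity along $P$ is equivalent to $\phi(P)\ge0$. If $(\xi,D)$ is $B$-regular, and $\Gamma\ge0$ is $\Q$-Cartier with $B+\Gamma$ a boundary, then $(\xi,D+\Gamma)$ is $(B+\Gamma)$-regular.
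\end{rem}

\begin{say}[The twisted field of a foliated pair]\label{say:foliation}
Let $(\sF,\Delta)$ be a foliated pair on $X$. Take a nonzero rational section $\xi$ of $\det\sF$, and put $K_\sF=-\dv\xi$ and $D=K_\sF+\Delta$. Here $k=0$, and $(\xi,D)$ is $0$-regular because $\Delta\ge0$. Along a prime divisor $P$ over $X$, a local generator of the determinant of the induced foliation has order $-\epsilon(P)$. Therefore
$$\phi(P)=-a(P,\sF,\Delta)-\epsilon(P),$$
and $\Nlc(\sF,\Delta)$ is the union of the centers of the $P$ with $\phi(P)>0$. If $K_X$ is $\Q$-Cartier, the pair $(T_X,0)$ has $\phi(P)=-A_X(P)$.
\end{say}

\subsection{Extension, restriction and positivity}

\begin{say}[A local cover]\label{say:cover}
Let $(Y,B)$ be a $\Q$-factorial lc pair with $B$ standard, and let $(\xi,D)$ be $B$-regular. We work near a point of $Y$.

Whether a gauge exhibits regularity along $P$ depends only on the numbers $\ord_Ph_i$. These can be taken to be zero for almost all $P$, and for $P\subseteq\lfloor B\rfloor$. By $\Q$-factoriality, one gauge then works for all $P$, and we apply it. Round the coefficient of $P$ in $D$ down to $\frac1m\Z$ if $A_B(P)=\frac1m$, and to $\Z$ if $A_B(P)=0$. This gives a divisor $D_0\le D$ such that $(\xi,D_0)$ is still $B$-regular.

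Let $\gamma\colon\widetilde Y\to Y$ be the normal finite cover obtained by taking $l$-th roots of local equations of $l(K_Y+B)$ and $lD_0$, for $l$ sufficiently divisible. Its ramification index over $P$ is $m$ if $A_B(P)=\frac1m$, and $1$ if $A_B(P)=0$. Hence $\gamma^*(K_Y+B)=K_{\widetilde Y}+\widetilde B$ is Cartier, $\widetilde B$ is reduced, $(\widetilde Y,\widetilde B)$ is lc, and $\gamma^*D_0=\dv h$ for some $h$. Regularity says that each $h\gamma^*\xi_I$ is a section of $\bigwedge^\bullet T_{\widetilde Y}(-\log\widetilde B)$ on the log smooth locus.
\end{say}

\begin{lemma}\label{lemma:extension}
In the situation of \ref{say:cover}, we have $\phi(P)\ge-A_B(P)$ for every prime divisor $P$ over $Y$.
\end{lemma}

\begin{proof}
Contract $h\gamma^*\xi_I$ with a generator of $\sO(K_{\widetilde Y}+\widetilde B)$. The result is a reflexive logarithmic form on an lc pair, so it has at most logarithmic poles on every log resolution by \cite[Theorem 1.5]{GKKP}. Thus $h\gamma^*\xi_I$ has order at least $-A_{\widetilde B}$ along every prime divisor over $\widetilde Y$. Orders and log discrepancies are both multiplied by the ramification index under $\gamma$, and $D\ge D_0$. The lemma follows.
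\end{proof}

\begin{say}[Restriction]\label{say:restriction}
In the situation of \ref{say:cover}, let $S$ be the normalization of a component of $\lfloor B\rfloor$, and suppose that $\phi(S)=0$. Define $B_S$ by adjunction: $K_S+B_S=(K_Y+B)_{|S}$. Rescale $(\xi,D)$ so that $\ord_S\xi=\ord_SD=0$, and choose a uniformizer $z$ of $\ord_S$. Send a vector field $\partial$ that is regular and tangent to $S$ at its generic point to $\partial_{|S}+(\partial\log z)_{|S}\,e_{k+1}$. This takes $\xi$ to a nonzero polyvector field $\xi_S$ on $S\times\mathbb{G}_m^{k+1}$. Another choice of $z$ changes $\xi_S$ by a gauge transformation. Put $D_S=D_{|S}$, and let $\phi_S$ be the weight function of $(\xi_S,D_S)$.
\end{say}

\begin{lemma}\label{lemma:restriction}
In the situation of \ref{say:restriction}, the following hold.
\begin{enumerate}
\item Let $\Gamma$ be a divisor on $Y$ with $\ord_S\Gamma=0$. For every prime divisor $T$ over $S$, there is a prime divisor $P$ over $Y$ with $\phi(P)=\phi_S(T)$, $A_B(P)=A_{B_S}(T)$ and $\ord_P\Gamma=\ord_T\Gamma_{|S}$.
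\item The boundary $B_S$ is standard, and $(\xi_S,D_S)$ is $B_S$-regular.
\item Let $N$ be a positive integer with $N\phi(P)\in A_B(P)\Z$ for all prime divisors $P\subset Y$. Then $N\phi_S(T)\in A_{B_S}(T)\Z$ for all prime divisors $T\subset S$ with $A_{B_S}(T)>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a model $(V,E)$, with $E$ containing the supports of $\dv z$, $B$, $D$ and $\Gamma$, on which $T$ is a component of the intersection of $S$ with another component of $E$. Let $P_l$ be the monomial valuation at $T$ with weight $l$ on $S$ and weight $1$ on the other component. Then $A_B(P_l)=A_{B_S}(T)$. If $\ord_Sf=0$, then $\ord_{P_l}f=\ord_Tf_{|S}$ for $l\gg0$. If $\ord_Sf>0$, then $\ord_{P_l}f\to\infty$. Apply this to local equations of multiples of $D$ and $\Gamma$, and to the coefficients of $\xi$ in a logarithmic coframe containing $d\log z$. By \ref{say:ideal}(2), the divisor $P_l$ satisfies (1) for $l\gg0$.

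Now let $T\subset S$ be a prime divisor. If $A_{B_S}(T)=0$, then $\phi_S(T)\ge0$ by (1) and Lemma \ref{lemma:extension}, which gives regularity along $T$.

Suppose that $A_{B_S}(T)>0$. Take the cover \ref{say:cover} near the image of a general point of $T$. Let $\widetilde S$ be the normalization of a component of $\widetilde B$ over $S$, and let $\widetilde T\subset\widetilde S$ lie over $T$, with ramification index $m$. The coefficient of $\widetilde T$ in the different is less than $1$, and it is an integer since $K_{\widetilde Y}+\widetilde B$ is Cartier. So it is zero, and $A_{B_S}(T)=\frac1m$. Moreover, $\widetilde Y$ and $\widetilde B$ are smooth at the generic point of the image of $\widetilde T$ (\cite[Proposition 4.5]{Kol}). Hence $h\gamma^*\xi$ restricts to a polyvector field on $\widetilde S\times\mathbb{G}_m^{k+1}$ with no pole along $\widetilde T$, if a local equation of $\widetilde S$ is used in place of $z$. Up to a unit, a power of this equation comes from $Y$. So the restriction agrees with the pull-back of $\xi_S$, multiplied by $h_{|\widetilde S}$, up to a gauge transformation defined on $S$ and one given by units. As $D_S\ge{D_0}_{|S}$, this proves (2).

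Under the hypothesis of (3), the divisor $N\gamma^*D$ is integral, hence Cartier at the generic point of $\widetilde T$. Therefore $Nm\ord_TD_S\in\Z$, as required.
\end{proof}

\begin{lemma}\label{lemma:CP}
Let $(Y,B)$ be an lc pair, let $Y\to Z$ be a projective surjective morphism, and let $(\xi,D)$ be a $B$-regular twisted field. If $K_Y+B$ is pseudo-effective on a very general fiber $F$, then so is $D$.
\end{lemma}

\begin{proof}
Pass to a log resolution, add the reduced exceptional divisor to the strict transform of $B$, and add a large multiple of it to the pull-back of $D$. We may thus assume that $(Y,B)$ is log smooth. We may also assume that $F$ is connected and that $Z$ has \'etale coordinates.

A nonzero $\xi_I$ with $|I|$ minimal is unchanged by gauge transformations, so it satisfies the regularity conditions along all prime divisors at once. Contract it with as many differentials of coordinates on $Z$ as possible without getting zero. The result is tangent to the fibers. It restricts to a nonzero $j$-vector field $\zeta$ on $F$, for some $j\ge0$, with $(\zeta,D_{|F})$ being $B_{|F}$-regular.

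If $j=0$, then $D_{|F}+\dv\zeta\ge0$. Otherwise, let $\gamma$ be a Kawamata cover adapted to $(F,B_{|F})$, and choose $l$ with $lD$ integral. The orbifold cotangent bundle is locally generated by the forms $z^{-b}dz$, so $\zeta^{\otimes l}$ defines a nonzero map
$$\big(\gamma^*\Omega^1(F,B_{|F})\big)^{\otimes jl}\to\gamma^*\sO_F(lD).$$
By \cite[Theorem 1.3]{CP}, every quotient of the source has nonnegative degree on the pull-back of every movable curve class on $F$. So $D_{|F}$ is pseudo-effective by \cite{BDPP}.
\end{proof}

\section{Degeneration of a foliation along a Koll\'ar component}

The goal of this section is Proposition \ref{prop:kollar}. Integrability of $\sF$ is used only here.

\begin{say}[Wronskians]\label{say:wronskian}
Let $K$ be a function field, and let $\partial_1,\dots,\partial_r$, with $r\ge1$, be linearly independent derivations whose $K$-span is closed under the Lie bracket. Put $\xi=\partial_1\wedge\dots\wedge\partial_r$, $n_p=\binom{p+r}{r}$ and $d_p=\binom{p+r}{r+1}$, so that $pn_p=(r+1)d_p$. For $f_1,\dots,f_{n_p}\in K$, define
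$$\Wr_p(f_1,\dots,f_{n_p})=\det(\partial^\alpha f_j)_{|\alpha|\le p,\ 1\le j\le n_p}.$$
By integrability, the $K$-span of the operators $\partial^\alpha$ with $|\alpha|\le p$ depends only on the span of the $\partial_i$. Its graded pieces for the order filtration are the symmetric powers of that span. Hence a change of basis multiplying $\xi$ by $\lambda$ multiplies $\Wr_p$ by $\lambda^{d_p}$. By the Leibniz rule, multiplying every $f_j$ by $g$ multiplies $\Wr_p$ by $g^{n_p}$.

Suppose that $\Wr_1(f_0,\dots,f_r)\ne0$. Then the monomials of degree $p$ in $f_0,\dots,f_r$ satisfy
\begin{equation}\label{eq:veronese}
\Wr_p\big((f^\beta)_{|\beta|=p}\big)\in\C^*\cdot\Wr_1(f_0,\dots,f_r)^{d_p}.
\end{equation}
Indeed, the two rules above reduce this to the case $f_0=1$ and $\partial_if_j=\delta_{ij}$, where the matrix is triangular with diagonal entries $\alpha!$.
\end{say}

\begin{say}[The cone]\label{say:cone}
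Let $X$, $x$ and $(\sF,\Delta)$ be as in Proposition \ref{prop:kollar}, and put $n=\dim X$. Shrink $X=\Spec R$ so that $m(K_\sF+\Delta)\sim0$ and $mK_X\sim0$ for some $m\ge1$. Let $S\subset Y$ be a Koll\'ar component over $x$, and write $(K_Y+S)_{|S}=K_S+B_S$. The pair $(S,B_S)$ is projective and klt.

Fix a uniformizer $t$ of $\ord_S$, and consider the ample divisor $L=(\dv t-S)_{|S}$. The graded ring $R_0$ of $R$ with respect to $\ord_S$ is a finitely generated subring of $\bigoplus_{j\ge0}H^0(S,jL)t^j$, and the two agree in all sufficiently divisible degrees. Let $\ini f\in R_0$ be the initial form of $f\in R$. For a nonzero homogeneous element $s=gt^j$ of $R_0$, put $\dv s=\dv g+jL\ge0$. Given $a\ge0$ and a valuation $u$ on $S$, put
$$w_{a,u}(s)=a\deg s+u(\dv s).$$

Choose a basis $\partial_1,\dots,\partial_r$ of the module of vector fields on $Y$ tangent to both $\sF$ and $S$ at the generic point of $S$. Use $\xi=\partial_1\wedge\dots\wedge\partial_r$ in \ref{say:foliation}, and write $mD=\dv h$. Then $\ord_S\xi=0$ and $\ord_Sh=m\phi(S)$. On $Y$, the twisted field $(\xi,\frac1m\dv h-\phi(S)S)$ is $S$-regular, with weight zero along $S$. Let $(\xi_S,D_S)$ be its restriction to $S$, and $\phi_S$ the weight function. We have $D_S\sim_\Q\phi(S)L$ and, extending $w_{a,u}$ to homogeneous fractions,
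\begin{equation}\label{eq:h}
\tfrac1m w_{a,u}(\ini h)=a\phi(S)+u(D_S).
\end{equation}

The $\partial_i$ induce derivations of degree zero of the field $\C(S)(t)$ of fractions of $R_0$. Their wedge product is $\xi_S$, and their span is closed under the Lie bracket. Denote their Wronskians by $\Wr_p^0$, and put
$$W_p=h^{d_p}\cdot(\Wr_p)^m\quad\text{and}\quad W_p^0=(\ini h)^{d_p}\cdot(\Wr_p^0)^m.$$
For nonzero $f_1,\dots,f_{n_p}\in R$, we have the following.
\begin{enumerate}
\item $W_p(f_1,\dots,f_{n_p})\in R$. This is checked in codimension one, using a local basis of $\sF$ and $\Delta\ge0$.
\item For every divisorial valuation $v$, we have $v(W_p(f_1,\dots,f_{n_p}))\ge m\big(\sum_jv(f_j)+d_p\phi(v)\big)$. For this, use a basis of the vector fields tangent to $\sF$ that are logarithmic along $v$.
\item If $W_p^0(\ini f_1,\dots,\ini f_{n_p})$ is nonzero, then it is the initial form of $W_p(f_1,\dots,f_{n_p})$.
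\end{enumerate}
The same constructions apply to the foliated pair $(T_X,0)$.
\end{say}

The next lemma transports a valuation from $X$ to the cone, without decreasing its weight or increasing its log discrepancy.

\begin{lemma}\label{lemma:degeneration}
Let $v$ be a prime divisor over $X$ with center $x$, and let $\kappa>0$ satisfy $v\le\kappa\ord_S$ on $R$. Let $\sK$ be the set of pairs $(a,u)$ such that $w_{a,u}(\ini f)\ge v(f)$ for all nonzero $f\in R$, and
\begin{equation}\label{eq:K}
a\phi(S)+\phi_S(u)\ge\phi(v),\qquad aA_X(S)+A_{B_S}(u)\le A_X(v).
\end{equation}
Then $\sK$ is compact. It carries a Radon probability measure $\mu$ such that $\int w_{a,u}(s)\,d\mu\le\kappa\deg s$ for every nonzero homogeneous $s\in R_0$.
\end{lemma}

\begin{proof}
Compactness follows from \ref{say:valuations} and the upper semicontinuity of $\phi_S$.

All elements of $R_0$ in this proof are homogeneous. By a \emph{norm} we mean a function $F$ on such elements, with values in $[0,\infty]$, such that $F(0)=\infty$, $F(\C^*)=0$, $F(ss')\ge F(s)+F(s')$, and $F(s+s')\ge\min\{F(s),F(s')\}$ when $\deg s=\deg s'$. We say that $F$ satisfies $(*_p)$ if
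$$F\big(W_p^0(s_1,\dots,s_{n_p})\big)\ge m\Big(\sum_jF(s_j)+d_p\phi(v)\Big)$$
for all $s_j$, and if the corresponding inequality holds for $(T_X,0)$ as well.

\smallskip\noindent\emph{Step 1.}
For $s\ne0$, put $F_0(s)=\max\{v(f)\mid\ini f=s\}$. This is a norm with $F_0(s)\le\kappa\deg s$, and it satisfies $(*_p)$ for all $p$ by \ref{say:cone}. Put $\bar F(s)=\lim_lF_0(s^l)/l$. This is again a norm, $F_0\le\bar F\le\kappa\deg$ on nonzero elements, and $\bar F(s^l)=l\bar F(s)$.

We claim that $\bar F$ satisfies $(*_1)$. Take $s_0,\dots,s_r$ with $W:=W_1^0(s_0,\dots,s_r)\ne0$. Given $\eta>0$, there is a constant $c_\eta$ such that $F_0(s^\beta)\ge\sum_j\beta_j(\bar F(s_j)-\eta)-c_\eta$ for all $\beta$. For each $j$, the sum of $\beta_j$ over all $\beta$ with $|\beta|=p$ is $d_p$. So \eqref{eq:veronese} and $(*_p)$ give
$$d_p\bar F(W)\ge F_0(W^{d_p})\ge m\Big(d_p\sum_j(\bar F(s_j)-\eta)-n_pc_\eta+d_p\phi(v)\Big).$$
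Divide by $d_p$, let $p\to\infty$, and then let $\eta\to0$. Since $n_p/d_p\to0$, this proves the inequality for $(\sF,\Delta)$. The argument for $(T_X,0)$ is the same.

\smallskip\noindent\emph{Step 2.}
Fix a nonzero $s^*\in R_0$. We construct a norm $F\ge\bar F$ satisfying $(*_1)$, with $F(s^*)=\bar F(s^*)$ and $F(ss')=F(s)+F(s')$ for all $s,s'$.

Consider the norms $F\ge\bar F$ that satisfy $(*_1)$, $F(s^l)=lF(s)$ and $F(s^*s)=\bar F(s^*)+F(s)$ for all $s$ and $l$. If a norm $F$ has the first two of these properties and $F(g)<\infty$, then so does the increasing limit
$$F_g(s)=\lim_{l\to\infty}\big(F(g^ls)-lF(g)\big).$$
For $(*_1)$, this holds because $W_1^0(g^ls_0,\dots,g^ls_r)=g^{lm(r+1)}W_1^0(s_0,\dots,s_r)$. Moreover, $F_g\ge F$ and $F_g(gs)=F(g)+F_g(s)$, and the third property passes from $F$ to $F_g$. In particular, our set of norms contains $\bar F_{s^*}$. It is stable under suprema of chains, so it has a maximal element $F$. Then $F_g=F$ whenever $F(g)<\infty$, which gives the required additivity.

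\smallskip\noindent\emph{Step 3.}
Choose $q\ne0$ such that $\Spec R_0[1/q]$ is smooth, and such that the function $\ini h$ and the field $\xi_S$ attached to $(T_X,0)$ have no zeros or poles there. Suppose that $q$ divides $s^*$, and let $F$ be given by Step 2.

The elements with $F=\infty$ span a homogeneous prime ideal $\mathfrak p$, and $q\notin\mathfrak p$. If $\mathfrak p\ne0$, there are $s_1\in\mathfrak p$ and $s_2,\dots,s_n\in R_0$ with independent differentials at a general point of the zero set of $\mathfrak p$. For $(T_X,0)$ we then have $W_1^0(1,s_1,\dots,s_n)\notin\mathfrak p$, contradicting $(*_1)$. Thus $\mathfrak p=0$, and $F$ extends to homogeneous fractions. Let $u$ be its restriction to $\C(S)$, and put $a=F(t)-u(L)$. Then $F=w_{a,u}$. We have $a\ge0$, since $u(\dv s)=0$ for some $s$ of positive degree.

Next, we have
$$W_1^0(1,s_1,\dots,s_r)=\pm\ini h\cdot\big(s_1\cdots s_r\cdot\xi_S(d\log s_1,\dots,d\log s_r)\big)^m.$$
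So $(*_1)$, \eqref{eq:h} and multilinearity give the first inequality in \eqref{eq:K}. They also give it for $(T_X,0)$. For that pair, the restricted weight function equals $-A_{B_S}$ on prime divisors by Lemma \ref{lemma:restriction}(1), and the ideal $\fb$ of \ref{say:ideal} is invertible. By \ref{say:ideal}(1), its value at $u$ is at most $-\sum_{P\subseteq E}u(P)A_{B_S}(P)$ for every sufficiently high model $(V,E)$ of $S$. It is therefore at most $-A_{B_S}(u)$. This is the second inequality in \eqref{eq:K}. As $F\ge F_0$, we conclude that $(a,u)\in\sK$.

\smallskip\noindent\emph{Step 4.}
Let $s\ne0$. Taking $s^*=s^lq$, we find $(a,u)\in\sK$ with $l\,w_{a,u}(s)\le\bar F(s^*)\le\kappa(l\deg s+\deg q)$. Letting $l\to\infty$, we see that the continuous function $(a,u)\mapsto w_{a,u}(s)-\kappa\deg s$ has nonpositive minimum on $\sK$. These functions are closed under addition. Hence the convex cone they generate misses the open cone of strictly positive functions. The Hahn--Banach and Riesz theorems now provide $\mu$.
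\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:kollar}]
Take a prime divisor with $\phi>0$ whose center contains $x$, a model on which it appears, and a closed point on it over $x$. A monomial valuation at that point, with weight $l\gg0$ on this divisor and weight $1$ on the other coordinates, still has $\phi>0$ by \ref{say:ideal}(2). We obtain a prime divisor $v$ over $X$ with center $x$ and $\phi(v)>0$.

\smallskip\noindent\emph{Step 1: the choice of $S$.}
For $k\gg0$, put $\fa=\{f\in R\mid v(f)\ge k\}$ and $c=\lct(X;\fa)$, so that $c\le A_X(v)/k<1$. By \cite[Proposition 2.10]{LX}, there is a Koll\'ar component $S$ over $x$ with $A_X(S)=c\ord_S\fa$. For general $g\in\fa$, the pair $(X,c\dv g)$ is lc and $\ord_Sg=\ord_S\fa$.

Let $\mathfrak j$ be the Jacobian ideal of $X$, and put $\ell=\lct(X;\mathfrak j)\in(0,\infty]$. Let $0\ne f\in R$ satisfy $v(f)>0$, and put $b=(k+A_X(v))/v(f)$. The multiplier ideal $\mathcal J(f^b)$ is contained in $\fa$. The subadditivity theorem of \cite{Tak} gives $\mathfrak j^{\,l-1}\mathcal J(f^{lb})\subseteq\mathcal J(f^b)^l\subseteq\fa^l$. When $lb$ is an integer, $f^{lb}\in\mathcal J(f^{lb})$. Therefore
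$$b\ord_Sf\ge\ord_S\fa-\ord_S\mathfrak j\ge\ord_S\fa-A_X(S)/\ell=(1-c/\ell)\ord_Sg.$$
In other words, $v\le\kappa\ord_S$ on $R$, where $\kappa$ is defined by
\begin{equation}\label{eq:kappa}
\kappa\ord_Sg=\frac{k+A_X(v)}{1-c/\ell}=k+O(1)\qquad(k\to\infty).
\end{equation}
Let $\sK$ and $\mu$ be given by Lemma \ref{lemma:degeneration}.

\smallskip\noindent\emph{Step 2: positivity on $S$.}
Put $\Gamma=c\dv(\ini g)$ and $\sigma=\phi(S)+c\ord_Sg$. By adjunction, $(S,B_S+\Gamma)$ is lc and $K_S+B_S+\Gamma\sim_\Q0$. By Lemma \ref{lemma:restriction} and Remark \ref{rem:regular}, the twisted field $(\xi_S,D_S+\Gamma)$ is $(B_S+\Gamma)$-regular. We have $D_S+\Gamma\sim_\Q\sigma L$, and its weight function $\psi$ satisfies
\begin{equation}\label{eq:psi}
a\sigma+\psi(u)=a\phi(S)+\phi_S(u)+c\,w_{a,u}(\ini g)\ge\phi(v)+ck\quad\text{on }\sK.
\end{equation}

Fix a rational number $\eta>0$. The function $A_{B_S}$ is bounded on $\sK$. By \eqref{eq:A}, and monotone convergence for nets of continuous functions against a Radon measure, there is a model $(V,E)$ of $S$ with $\int A_{V,E}(u)\,d\mu\le\eta$. Let $\rho\colon(V',E')\to S$ be the model given by Lemma \ref{lemma:approx} for $\psi$. Define $M=\sum_{P\subseteq E'}m_PP$, where $m_P=\psi(P)$ if $P$ is $\rho$-exceptional, and $m_P=\max\{\psi(P),0\}$ otherwise. Then
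\begin{equation}\label{eq:M}
u(M)\ge\psi(u)-A_{V,E}(u).
\end{equation}

Let $B'$ be the sum of the strict transform of $B_S+\Gamma$ and the reduced exceptional divisor of $\rho$. Then $K_{V'}+B'$ is pseudo-effective. Along each prime divisor of $V'$, the twisted field $(\xi_S,\rho^*(D_S+\Gamma)-M)$ either has weight zero or is the same as on $S$. So it is $B'$-regular, and $\sigma\rho^*L-M$ is pseudo-effective by Lemma \ref{lemma:CP}.

It follows that $(\sigma+\eta)\rho^*L-M$ is big. Since $\rho_*M\ge0$, for sufficiently divisible $j$ there is a nonzero $s\in R_0$ of degree $j(\sigma+\eta)$ with $\rho^*\dv s\ge jM$. By Lemma \ref{lemma:degeneration}, \eqref{eq:psi} and \eqref{eq:M},
$$\kappa(\sigma+\eta)\ge\frac1j\int w_{a,u}(s)\,d\mu\ge\int\big(a\sigma+u(M)\big)\,d\mu\ge\phi(v)+ck-\eta.$$
Letting $\eta\to0$, we obtain
$$\kappa\phi(S)\ge\phi(v)-c(\kappa\ord_Sg-k).$$
By \eqref{eq:kappa} and $c\le A_X(v)/k$, the right hand side is positive for $k\gg0$. Thus $\phi(S)>0$.
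\end{proof}

\section{A gap for weight functions}\label{sec:gap}

We now show that a weight function cannot be positive by only a small margin on the lc places of a complement. Positive integers $n$ and $N$ are fixed.

\begin{defn}
An \emph{$N$-structure} on a normal variety $Y$ consists of boundaries $B\le B^+$ and a twisted field $(\xi,D)$, subject to the following conditions.
\begin{enumerate}
\item The pairs $(Y,B)$ and $(Y,B^+)$ are lc, $B$ is standard, and $NA_{B^+}(P)\in\Z$ for all prime divisors $P$ over $Y$.
\item The field $(\xi,D)$ is $B$-regular, and $N\phi(P)\in A_B(P)\Z$ for all prime divisors $P\subset Y$.
\item We have $\phi(P)\ge-A_B(P)$ for all prime divisors $P$ over $Y$.
\end{enumerate}
We put $L=-(K_Y+B)$, and let $\Sigma$ be the set of prime divisors over $Y$ with $A_{B^+}=0$. By (1), $\Sigma$ contains every $P$ with $A_B(P)<1/N$. When $Y$ is $\Q$-factorial, (3) follows from Lemma \ref{lemma:extension}.
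\end{defn}

\begin{say}[Two operations]\label{say:operations}
Let $(Y',{B^+}')$ be a $\Q$-factorial pair crepant birational to $(Y,B^+)$. Let $\sE\subseteq\Sigma$ be a finite set of prime divisors on $Y'$ containing all those that are exceptional over $Y$. Define $B'$ and $D'$ by giving $P\in\sE$ the coefficients $1$ and $-\ord_P\xi$, and keeping the coefficients of $B$ and $D$ elsewhere. The new weight function $\phi'$ vanishes on $\sE$. We obtain an $N$-structure on $Y'$ with the same set $\Sigma$, the \emph{modification along $\sE$}.

Suppose now that $\phi\le0$ on the lc places of $(Y,B)$, so that $\phi=0$ on them by (3). Take a $\Q$-factorial dlt modification of $(Y,B)$ (see \cite{Fuj}), and modify along its exceptional divisors. This changes neither $\phi$ nor $A_B$, and replaces $L$ and $D$ by their pull-backs. We may thus assume that $Y$ is $\Q$-factorial and klt. In that case, Lemma \ref{lemma:restriction} with $\Gamma=B^+-B$ shows that the normalization $S$ of any component of $\lfloor B\rfloor$ inherits an $N$-structure, the \emph{restriction to $S$}. Any inequality $\phi\le\tau A_B$ valid on $\Sigma$ is inherited as well.
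\end{say}

\begin{lemma}\label{lemma:degree}
For $0<\lambda\le1/N$, there is a constant $c=c(n,N,\lambda)\ge1$ with the following property. Consider an $N$-structure on a $\Q$-factorial klt variety $Y$, and a projective surjective morphism $Y\to Z$ with $\dim Z<\dim Y\le n$. Suppose that $K_Y+B^+\equiv_Z0$, that $-K_Y$ and $D$ are big over $Z$, and that $\phi\le0$ on $\Sigma$. Then there is a linear form $\deg$ on $N^1(Y/Z)$, nonnegative on effective divisors, such that
$$\deg(-K_Y)\le c\quad\text{and}\quad\deg D+\deg L\ge1/c.$$
If $A_B\ge\lambda$ on all prime divisors over $Y$ that dominate $Z$, then moreover $\deg D\ge1/c$.
\end{lemma}

\begin{proof}
By \cite[Corollary 1.4.3]{BCHM}, there is a $\Q$-factorial $Y_1\to Y$ extracting exactly the finitely many divisors with $A_Y<\lambda$. The pull-back of $K_Y$ is $K_{Y_1}+\Delta_1$ with $\Delta_1\ge0$. So $Y_1$ is $\lambda$-lc, and $K_{Y_1}$ is not pseudo-effective over $Z$. A $K_{Y_1}$-MMP over $Z$ ends with a Mori fiber space $Y_2\to Z_2$, whose general fiber is a $\lambda$-lc Fano variety. These form a bounded family by \cite[Theorem 1.1]{Bir21}. Hence there is a general complete intersection curve $C$ in a general fiber with $-K_{Y_2}\cdot C$ bounded in terms of $n$ and $\lambda$. It lies in the smooth locus of $Y_2$.

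For a divisor $G$ on $Y$, let $G_2$ be the push-forward to $Y_2$ of its pull-back to $Y_1$, and put $\deg G=G_2\cdot C$. Then $\deg(-K_Y)\le-K_{Y_2}\cdot C$ and $\deg D>0$.

Let $\sE$ be the finite set of prime divisors on $Y_2$ with $A_B<\lambda$. Any other prime divisor $P\subset Y_2$ is a divisor on $Y$ with $A_B(P)=1/m\ge\lambda$, and $\ord_PD=\phi(P)-\ord_P\xi$ lies in $\frac1{Nm}\Z$. Thus
$$G=D_2-\sum_{P\in\sE}\phi(P)P$$
has coefficients in $\frac1q\Z$, where $q=N\cdot\lfloor1/\lambda\rfloor!$. Since $\sE\subseteq\Sigma$, we have $0\le-\phi(P)\le A_B(P)=\ord_P(B^+-B)$ for $P\in\sE$. As $B^+-B\equiv_ZL$, this gives
$$0<\deg D\le G\cdot C\le\deg D+\deg L.$$
But $G\cdot C\in\frac1q\Z$, so $G\cdot C\ge1/q$. Under the additional hypothesis, no member of $\sE$ meets $C$, and $G\cdot C=\deg D$.
\end{proof}

\begin{prop}\label{prop:gap}
There are constants $\varepsilon_n,\delta_n\in(0,1/N)$, depending only on $n$ and $N$, such that the following hold for every $N$-structure on a variety $Y$ of dimension at most $n$.
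\begin{enumerate}
\item[$(\mathrm a_n)$] If $\phi\le\varepsilon_nA_B$ on $\Sigma$, then $\phi\le0$ on $\Sigma$.
\item[$(\mathrm b_n)$] Let $Y\to Z$ be projective and surjective, with $\dim Z<\dim Y$. Suppose that $K_Y+B^+\equiv_Z0$ and that $L$ is nef and big over $Z$. If $\tau>0$ satisfies $D\equiv_Z\tau L$, and $\phi\le\tau A_B$ on $\Sigma$, then $\tau>\delta_n$.
\end{enumerate}
\end{prop}

\begin{proof}
We argue by induction on $n$. Statement $(\mathrm b_0)$ is empty. In both statements we may assume that $Y$ is $\Q$-factorial and klt, by \ref{say:operations}. Any member of $\Sigma$ can then be extracted, by \cite[Corollary 1.4.3]{BCHM} applied to $(Y,(1-\eta)B^+)$ for small $\eta>0$.

\smallskip\noindent\emph{Step 1: $(\mathrm b_{n-1})$ implies $(\mathrm a_n)$, with $\varepsilon_n=\delta_{n-1}$.}
Suppose that $\phi$ is positive somewhere on $\Sigma$. The members of $\Sigma$ correspond to the rational rays in finitely many cones of monomial valuations. On these cones, $A_B$ is linear and $\phi$ is rational piecewise linear. So there are $S\in\Sigma$ and $0<\tau\le\varepsilon_n$ such that $\phi\le\tau A_B$ on $\Sigma$ and $\phi(S)=\tau A_B(S)>0$. Since $\tau<1/N$, the divisor $S$ is exceptional over $Y$.

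Let $\pi\colon Y'\to Y$ extract $S$, with $-S$ relatively ample, and modify along $S$. Then
$$L'=\pi^*L-A_B(S)S\quad\text{and}\quad D'=\pi^*D-\phi(S)S.$$
Hence $L'$ is ample over $Y$, $D'\equiv_Y\tau L'$, and $\tau A_{B'}-\phi'=\tau A_B-\phi$. The restriction to the normalization of $S$, with its morphism to $\pi(S)$, contradicts $(\mathrm b_{n-1})$.

\smallskip\noindent\emph{Step 2: $(\mathrm a_n)$ and $(\mathrm b_{n-1})$ imply $(\mathrm b_n)$.}
Put $c_0=c(n,N,1/N)$. Choose $\lambda>0$ with $2\lambda\le\varepsilon_n$ and $4\lambda c_0^2\le\delta_{n-1}$. Then choose $0<\delta_n\le\lambda$ with $\delta_n<c(n,N,\lambda)^{-2}$. Suppose that $\tau\le\delta_n$. By $(\mathrm a_n)$, we have $\phi\le0$ on $\Sigma$.

If $A_B\ge\lambda$ on all prime divisors dominating $Z$, then Lemma \ref{lemma:degree} gives $1/c\le\deg D=\tau\deg L\le\tau c$, with $c=c(n,N,\lambda)$. This contradicts the choice of $\delta_n$. So there is $S\in\Sigma$ dominating $Z$ with $A_B(S)<\lambda$.

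Let $\pi\colon Y_1\to Y$ extract $S$, or be the identity if $S\subset Y$, and let $(Y_1,B_1^+)$ be the crepant pull-back of $(Y,B^+)$. The divisor $K_{Y_1}+B_1^+-S\equiv_Z-S$ is not pseudo-effective over $Z$. Since $Y_1$ is $\Q$-factorial and klt, an MMP for this divisor with ample scaling ends with a Mori fiber space $Y'\to Z'$ over $Z$ (\cite[Corollary 1.3.3]{BCHM}, after perturbing the boundary). The variety $Y'$ is $\Q$-factorial and klt. The divisor $S$ is not contracted, and it is ample over $Z'$. Equip $Y'$ with the modification along $S$.

Put $a=\tau A_B(S)-\phi(S)$, so that $0\le a\le2\lambda$. The push-forward of $\pi^*(D-\tau L)$ to $Y'$ is $D'-\tau L'-aS$. Both divisors are numerically trivial over $Z$, so their pull-backs to a common resolution agree by the negativity lemma. Consequently
$$D'\equiv_Z\tau L'+aS\quad\text{and}\quad(\tau A_B-\phi)(P)=(\tau A_{B'}-\phi')(P)+a\ord_PS$$
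for all $P$, where $S$ is regarded as a divisor on $Y'$. It follows that $\phi'\le2\lambda A_{B'-S}$ on $\Sigma$. Since $\phi'(S)=0$, replacing $B'$ by $B'-S$ gives another $N$-structure. Applying $(\mathrm a_n)$ to it, we get $\phi'\le0$ on $\Sigma$.

The divisor $D'$ is the push-forward of $\pi^*D-\phi(S)S$, so it is big over $Z$, and hence ample over $Z'$. The divisor $-K_{Y'}\equiv_Z{B^+}'\ge S$ is ample over $Z'$ as well. Apply Lemma \ref{lemma:degree} to $Y'\to Z'$, with $1/N$ in place of $\lambda$. We have $\deg L'=\deg({B^+}'-B')\ge0$ and $\deg L'+\deg S\le\deg(-K_{Y'})\le c_0$. Therefore
$$\deg D'\le2\lambda c_0\quad\text{and}\quad\deg L'\ge\frac1{c_0}-2\lambda c_0\ge\frac1{2c_0}.$$
As $\rho(Y'/Z')=1$, the divisor $L'$ is ample over $Z'$, and $D'\equiv_{Z'}\tau'L'$ with $0<\tau'\le4\lambda c_0^2\le\delta_{n-1}$.

If $Y'\to Z'$ has relative dimension at least $2$, the restriction to the normalization of $S$ contradicts $(\mathrm b_{n-1})$. Otherwise a general fiber $F$ is a smooth rational curve. The standard boundary $B'_{|F}$ has degree less than $2$ and contains a point of coefficient $1$. So it has at most one other point, of coefficient $1-1/m$ say, with $m\ge1$. Then $L'\cdot F=1/m$, while $D'\cdot F\in\frac1{Nm}\Z$. Thus $\tau'\ge1/N$, which is again a contradiction.
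\end{proof}

\begin{cor}\label{cor:gap}
Let $(\sF,\Delta)$ be a foliated pair of positive rank on a $\Q$-factorial klt variety $X$ of dimension $n\ge2$, with weight function $\phi$. There is $\varepsilon>0$, depending only on $n$ and a common denominator of the coefficients of $\Delta$, such that every closed point of $\Nlc(\sF,\Delta)$ lies in the center of a prime divisor $P$ over $X$ with $\phi(P)>\varepsilon A_X(P)$.
\end{cor}

\begin{proof}
Let $x$ be such a point, and let $S\subset Y$ be given by Proposition \ref{prop:kollar}. By boundedness of complements (\cite[Theorem 1.8]{Bir19}), there is $N$ depending only on $n$ such that, after shrinking $X$ around $x$, some lc pair $(Y,B_Y^+)$ satisfies $B_Y^+\ge S$ and $N(K_Y+B_Y^+)\sim0$. We may assume that $N\Delta$ is integral. Let $B^+$ be the push-forward of $B_Y^+$ to $X$. Shrink $X$ further, so that every lc center of $(X,B^+)$ contains $x$.

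The boundaries $0\le B^+$ and the twisted field of \ref{say:foliation} form an $N$-structure on $X$. We have $S\in\Sigma$ and $\phi(S)>0$. By $(\mathrm a_n)$, some $P\in\Sigma$ has $\phi(P)>\varepsilon_nA_X(P)$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The question is local, so we assume that $X$ is affine. If $\sF=0$, then $\Nlc(\sF,\Delta)$ is the support of $\Delta$. If $X$ is a curve, it is contained in that support. We may therefore suppose that $\sF\ne0$ and $\dim X\ge2$.

Let $\pi\colon Y\to X$ be given by Lemma \ref{lemma:lifting} below. Then $\Nlc(\sF,\Delta)$ is the image of $\Nlc(\sF_Y,\Delta_Y)$, and $\pi$ is proper. So we may assume that $X$ is $\Q$-factorial and klt.

Let $\varepsilon$ be as in Corollary \ref{cor:gap}, and let $x$ be a point in the closure of $\Nlc(\sF,\Delta)$. For an open neighborhood $U$ of $x$, let $\sK_U$ be the set of valuations $u$ on $U$ with $A_X(u)\le1$ and $\phi(u)\ge\varepsilon$. This set is compact, by \ref{say:valuations} and the upper semicontinuity of $\phi$. It is nonempty, since $U$ meets $\Nlc(\sF,\Delta)$ and we can take $\ord_P/A_X(P)$ with $P$ as in Corollary \ref{cor:gap}. As $\sK_{U\cap U'}=\sK_U\cap\sK_{U'}$, some valuation $u$ belongs to all the $\sK_U$. The closure of its center contains $x$.

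Since $A_X(u)$ is finite, \eqref{eq:A} provides a model $(V,E)$ with $A_{V,E}(u)<\varepsilon$. By Lemma \ref{lemma:approx}, there is a model $(V',E')$ with
$$\sum_{P\subseteq E'}u(P)\phi(P)\ge\phi(u)-A_{V,E}(u)>0.$$
So some $P\subseteq E'$ has $u(P)>0$ and $\phi(P)>0$. The first inequality shows that the center of $P$ on $X$ contains $x$. The second then gives $x\in\Nlc(\sF,\Delta)$.
\end{proof}

\begin{lemma}\label{lemma:lifting}
Let $(\sF,\Delta)$ be a foliated pair on a normal variety $X$. There is a projective birational morphism $\pi\colon Y\to X$, with $Y$ $\Q$-factorial and klt, such that the induced foliation $\sF_Y$ satisfies $\pi^*(K_\sF+\Delta)=K_{\sF_Y}+\Delta_Y$ with $\Delta_Y\ge0$.
\end{lemma}

\begin{proof}
Start from a log resolution of $X$ with its reduced exceptional divisor, and run an MMP over $X$ for this pair, with scaling of an ample divisor. Either it terminates or the scaling coefficients tend to zero, and only finitely many steps are divisorial (\cite[Theorem 2.3]{Fuj}). We thus reach a $\Q$-factorial dlt pair $(Y,E)$, where $E$ is the reduced exceptional divisor of $\pi\colon Y\to X$, such that $K_Y+E$ is a limit of divisors movable over $X$. In particular, for every component $S$ of $E$, the divisor $(K_Y+E)_{|S}$ is pseudo-effective on a very general fiber of $S\to\pi(S)$.

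Let $(\xi,D)$ be the twisted field of $(\sF,\Delta)$, and put $G=\sum_{S\subseteq E}\phi(S)S$. By Remark \ref{rem:regular}, the field $(\xi,\pi^*D-G)$ is $E$-regular. By Lemmas \ref{lemma:restriction} and \ref{lemma:CP}, the divisor $-G$ is pseudo-effective on a very general fiber of $S\to\pi(S)$, for every $S$.

Write $G=G^+-G^-$, with $G^+$ and $G^-$ effective and without common components. Suppose that $G^-\ne0$. By the negativity lemma (\cite[Lemma 3.6.2]{BCHM}), some component $S$ of $G^-$ is covered by $\pi$-contracted curves $C$ with $G^-\cdot C<0$. A general such curve has $-G\cdot C<0$, a contradiction. Thus $G\ge0$. The coefficient of $S\subseteq E$ in $\Delta_Y$ is $\phi(S)+\epsilon(S)$, so $\Delta_Y$ is effective.
\end{proof}

\begin{question}
Does Theorem \ref{thm:main} remain true when $\Delta$ is not effective, or when $\sF$ is a distribution that is not closed under the Lie bracket?
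\end{question}

\end{document}
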